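\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\tX}{\widetilde X}
\newcommand{\hX}{\widehat X}
\newcommand{\calT}{{\mathcal T}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Symmetric differentials on surfaces]{On symmetric differentials on surfaces\\ with infinite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Esnault asked whether a complex projective manifold with infinite fundamental group has a nonzero symmetric differential. We prove this for a surface whose fundamental group has an infinite quotient with finite subgroups of bounded order and FC-centre of finite rank. This includes every aspherical surface. No linear representation is assumed. The proof extracts approximate subgroups of the fundamental group from sections vanishing along a diagonal.
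\end{abstract}

\maketitle

\section{Introduction}

The relation between the fundamental group of a complex projective manifold $X$ and its symmetric differentials, the sections of $S^m\Omega^1_X$ for $m>0$, is a topic that goes back to Severi. By Hodge theory, $X$ has a nonzero one-form exactly when $\pi_1(X)$ has infinite abelianization. The following is recorded in~\cite{BKT}.

\begin{prob}[Esnault]\label{P:E}
If $\pi_1(X)$ is infinite, does $X$ have a nonzero symmetric differential?
\end{prob}

Extending work of Arapura, Katzarkov, Zuo, and Klingler, Brunebarbe, Klingler, and Totaro~\cite{BKT} showed that it does when $\pi_1(X)$ has a linear representation with infinite image. Without that hypothesis, $L^2$ methods produce holomorphic tensors, but not symmetric ones~\cite{BC}. For surfaces the problem reduces to those of general type, and Bogomolov's Riemann--Roch argument settles those with $c_1^2>c_2$. See~\cite{Cam22,HP} for related questions on surfaces.

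The \emph{FC-centre} of a group consists of the elements with finitely many conjugates. Our main result replaces linearity by two finiteness conditions.

\begin{thm}\label{T:main}
Let $X$ be a smooth complex projective surface. Suppose that $\pi_1(X)$ has an infinite quotient $\Gamma$ whose finite subgroups have bounded order and whose FC-centre contains no free abelian group of infinite rank. Then $X$ has a nonzero symmetric differential.
\end{thm}

Both conditions hold for groups of finite virtual cohomological dimension, and for groups acting properly and cocompactly on a CAT(0) space~\cite[II.2.8, II.7.6]{BH}. They also hold for torsion-free groups with trivial FC-centre.

\begin{cor}
Every aspherical smooth projective surface has a nonzero symmetric differential. So does every smooth projective surface whose fundamental group has an infinite quotient that is CAT(0), or has finite virtual cohomological dimension, or is torsion-free and simple.
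\end{cor}

This falls short of solving Problem~\ref{P:E} for all surfaces, and we say nothing about higher dimensions. We do obtain a restriction on an arbitrary two-dimensional counterexample. A \emph{$K$-approximate subgroup} is a finite symmetric set $S\ni1$ such that $S^2$ is covered by $K$ left translates of $S$. An element $\gamma$ \emph{commensurates} a sequence $(S_n)$ if each of $S_n$ and $\gamma S_n\gamma^{-1}$ is covered by a number of left translates of the other that is bounded in $n$.

\begin{thm}\label{T:approx}
Let $X$ be a smooth complex projective surface with no nonzero symmetric differential, and let $\Gamma$ be an infinite quotient of $\pi_1(X)$. For some $K$, there is a sequence of $K$-approximate subgroups $S_n\subset\Gamma$ with $|S_n|\to\infty$ that is commensurated by a subgroup of finite index in $\Gamma$.
\end{thm}

Let $\tX$ be the covering with group $\Gamma$. We study sections on $(\tX\times\tX)/\Gamma$ that vanish to high order along the diagonal. They are forced to be small only over a finite set $D\subset\Gamma$. The Hodge index theorem, applied to the same construction with three factors, shows that $D$ has many multiplicative relations, and this gives $S_n$. If the commensurator had infinite index, sections on the corresponding covering would make $D$ too small.

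Several of the ideas are borrowed. Comparing $L^2$ sections on a covering with their jets along a compact submanifold is the method of Napier and Ramachandran~\cite{NR} for Nori's weak Lefschetz theorem. The space $(\tX\times\tX)/\Gamma$, and the monodromy on image germs of maps to Hilbert projective space, appear in~\cite{OAI}. Differentiating sections in a parameter is familiar from~\cite{EKL}, and recovering a group from many incidences from~\cite{ES}.

Section~\ref{S:none} collects consequences of having no symmetric differentials. We define the sets $D$ in Section~\ref{S:diag} and count their relations in Section~\ref{S:tri}. Both theorems are deduced in Section~\ref{S:main} using Lemma~\ref{L:interp}, whose proof occupies Section~\ref{S:proof}.

\section{Surfaces without symmetric differentials}\label{S:none}

From now on, $X$ is a smooth projective surface with no nonzero symmetric differential, and $\Gamma$ is an infinite quotient of $\Pi:=\pi_1(X)$. Write $\hX$ for the universal covering, $\Omega$ for $\Omega^1_X$, and $\xi$ for the tautological class on $\PP:=\operatorname{Proj}S^\bullet\Omega$. Then $\xi$ is not big. Taking norms shows that finite \'etale coverings of $X$ also have no nonzero symmetric differential.

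\begin{prop}\label{P:basic}
\begin{enumerate}
\item Every finite-dimensional complex representation of a finite index subgroup of $\Pi$ has finite image.
\item The surface $X$ is of general type.
\item No compact curve passes through a very general point of $\tX$.
\end{enumerate}
\end{prop}

\begin{proof}
Statement (1) is~\cite[Theorem 0.1]{BKT}. If a blow-up of $X$ fibres over a curve $B$ with general fibre $F$, then $\pi_1(F)\to\Pi\to\pi_1^{\rm orb}(B)\to1$ is exact. The last group is linear, hence finite, so the image of $\pi_1(F)$ has finite index. Thus $F$ has genus at least two and infinite image in $\Gamma$. Surfaces of Kodaira dimension zero have virtually abelian fundamental group, so (2) follows from the classification. Statement (3) follows from the existence of the $\Gamma$-reduction~\cite{Cam94,Kol}, whose base can be neither a point nor a curve.
\end{proof}

A unitary representation of $\Pi$ on a Hilbert space $V$ gives a flat bundle $\mathcal V$ on $X$.

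\begin{lemma}\label{L:rank}
Let $\theta\ne0$ be a holomorphic section of the tensor product of $\mathcal V$ with a line bundle. If the map $[\theta]$ from $\hX$ to the space of lines in $V$ has rank at most one, then $V$ has a nonzero finite-dimensional invariant subspace.
\end{lemma}

\begin{proof}
The coefficients of $\theta$ generate a coherent ideal, so after blowing up $X$ we may assume that $[\theta]$ is holomorphic. If it is constant we are done. Otherwise its affine coordinates are local first integrals of one foliation. These are all functions of a single holomorphic function~\cite{MM}. Normalizing the image germ, we may write $[\theta]=g\circ h$ locally, where $h$ is a nonconstant function and $g$ is an injective holomorphic map of a disc.

Germs of such discs, up to reparametrization, form a Riemann surface on which $\Pi$ acts. The map $[\theta]$ factors equivariantly through one component $\mathcal C$. Lift it to the universal covering $\widehat{\mathcal C}$. The lift is equivariant for a homomorphism $\Pi\to\operatorname{Aut}\widehat{\mathcal C}\subset PGL(2,\CC)$, which has finite image. The image of $\hX$ in $\widehat{\mathcal C}$ is therefore compact as well as open, so $\widehat{\mathcal C}=\PP^1$. A holomorphic image of $\PP^1$ spans a finite-dimensional subspace.
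\end{proof}

\begin{prop}\label{P:forms}
For every unitary representation $V$ we have $H^0(X,\Omega\otimes\mathcal V)=0$. Consequently $\Pi$ has property (T).
\end{prop}

\begin{proof}
Let $\theta\neq0$ be such a form. We may assume that its values span a dense subspace. Then $V$ has no nonzero finite-dimensional invariant subspace, as projecting to one would give a one-form on a finite covering of $X$. The same then holds for $V\otimes V$. By Stokes' theorem $\theta$ is closed, so $\theta=df$ for some $f\colon\hX\to V$.

If $f$ has rank one, its tangent line contradicts Lemma~\ref{L:rank}. Suppose that $f$ has rank two, and consider its second fundamental form $\mathrm{II}$ at a general point, as a linear system of binary quadrics. If $\mathrm{II}(w,\cdot)=0$ for some $w\ne0$, then $[\wedge^2\theta]$ has rank at most one, again contradicting Lemma~\ref{L:rank}.

If the system is spanned by one nondegenerate quadric, choose local coordinates along its null directions. Then $f_{11},f_{22}\in\langle f_1,f_2\rangle$. Differentiating shows that $\langle f_1,f_2,f_{12}\rangle$ is constant, which is impossible.

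Thus the system contains two independent quadrics. Their Jacobian is nonzero, so $\mathrm{II}(\cdot,v)$ is injective for general $v$. Hence $[v]\mapsto[df(v)]$ is generically an immersion. After resolving its base locus, the Fubini--Study form shows that $\xi$ minus an effective divisor is nef and big, a contradiction.

If $\Pi$ did not have property (T), there would be a nonzero harmonic one-form with coefficients in a unitary representation~\cite{Mok,KS}. Its $(1,0)$ part and the conjugate of its $(0,1)$ part are holomorphic.
\end{proof}

\section{Sections vanishing along the diagonal}\label{S:diag}

Fix an ample line bundle with positive curvature form $\omega$, and use $\omega$ to measure distances on all coverings. On a covering of $X$ or of a power of $X$, the distance to any set is within a constant of a smooth function with bounded first and second derivatives. All cutoff functions are made from these.

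Let $L$ be a sufficiently high power of this line bundle. Then $L$ and $H:=\xi+2L$ are very ample, and each section of $\Omega\otimes L^2$ is the leading term of a section of $L\boxtimes L$ on $X\times X$ vanishing on the diagonal. Also, by H\"ormander's estimate with Lipschitz weights, for each point $y$ of any covering of $X$ there is a section $g_y$ of $L$ that vanishes at the other points of the fibre through $y$ and satisfies
\begin{equation}\label{E:peak}
 |g_y(y)|=1,\qquad |g_y(z)|\le Ce^{-\kappa\dist(y,z)}.
\end{equation}
Here $\kappa$ exceeds the exponential growth rate of volume in $\hX$. Unless marked with a subscript, the positive constants $c,C$ are independent of the parameters $a,j,m,t$ below and of the covering. Fix $C_0$ with $1+\sum_{\gamma\in\Gamma}|g_y(\gamma z)|\le C_0$ for all $y,z\in\tX$.

Let $Z:=(\tX\times\tX)/\Gamma$, which contains the diagonal $\Delta\simeq X$. Consider the $L^2$ holomorphic sections of $L^a\boxtimes L$ on $Z$. Those vanishing to order at least $j$ along $\Delta$ have leading terms forming a space
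\[
 W^a_j\ \subset\ H^0(X,S^j\Omega\otimes L^{a+1}).
\]
Those vanishing to order at least $t$ have codimension $M_a(t):=\sum_{j<t}\dim W_j^a$.

\begin{lemma}\label{L:W}
We have $\dim W^a_j\le C_a(j+1)^2$. The number $M_a(t)$ is nondecreasing in $a$, and $M_a(t)\ge caM_2(t)$ for $a\ge2$.
\end{lemma}

\begin{proof}
As $H^0(S^j\Omega\otimes L^{-1})=0$, restriction to a smooth curve in $|(a+2)L|$ is injective on $W^a_j$. This gives the first bound. Multiplying by a section of $L$ in the first variable gives monotonicity.

Let $\sigma,\tau\in H^0(L^4)$ have no common component. In a relation $\sum_{i=0}^k\sigma^i\tau^{k-i}w_i=0$ with $w_i\in W_j^2$, the first nonzero $w_i$ would be divisible by $\sigma$, which is impossible. Thus $\dim W_j^{2+4k}\ge(k+1)\dim W^2_j$.
\end{proof}

Choose finitely many coordinate balls of radius $4$ in $X$, each relatively compact in a chart where $L$ is trivialized by a global section and the coordinates are ratios of sections of $L$ to it. We require that the concentric balls $U_i$ of radius $\delta<1/100$ cover $X$. We also take the $U_i$ so small that a section of $L$ bounded by $C_0$ within distance $1$ of the centre, and of norm at least $1/4$ at the centre, has norm at least $1/8$ on $U_i$. Fix a lift of each ball to $\tX$, keeping its name, and let $o_i$ be its centre.

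Throughout, $a\geq a_0$, where $a_0$ is a large constant. A \emph{witness} for $(\gamma,i,i')$ is a point $x'\in U_i$ and a section $s$ of $L^\ell\boxtimes L$ on $Z$, with $1\le\ell\le a$, that vanishes to order at least $t$ along $\Delta$ and satisfies
\begin{equation}\label{E:witness}
\begin{gathered}
 |s|\le e^a\ \text{ on }Z,\qquad |s(x',\gamma o_{i'})|\ge\tfrac14,\\
 |s(x',y)|\le C_0\ \text{ when }\dist(y,\gamma o_{i'})\le2a.
\end{gathered}
\end{equation}
Let $D(t,a)$ be the set of $\gamma\in\Gamma$ such that some $(\gamma,i,i')$ has no witness.

\begin{lemma}\label{L:count}
There is a finite set $F\subset\Gamma$, depending on $a$, with the following property. Let $P\subset\Gamma$ be a subgroup, $1\le\ell\le a$, and $N\le a^2$. Suppose that for each $i$ there are points $x_1,\dots,x_N\in U_i$ and $P$-invariant sections $f_1,\dots,f_N$ of $L^{\ell-1}$ on $\tX$ with
\[
 |f_k(x_l)|=\delta_{kl}\qquad\text{and}\qquad|f_k|\le e^{a/2}.
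\]
If $A\subset D(t,a)$ is finite and $\gamma A\cap AF=\emptyset$ for all $\gamma\in F\smallsetminus P$, then $|A|\le CM_\ell(t)/N$.
\end{lemma}

\begin{proof}
We may assume that one pair $(i,i')$ has no witness for any element of $A$. Set $h_k:=f_kg_{x_k}$ and $g:=g_{o_{i'}}$. For a vector $z=(z_{k\alpha})\in\CC^{N|A|}$, define an $L^2$ section on $Z$ by
\[
 s_z(x,y)\ :=\ \sum_{\gamma\in\Gamma}\ \sum_{k=1}^N\ \sum_{\alpha\in A}z_{k\alpha}\,h_k(\gamma x)\,g(\alpha^{-1}\gamma y).
\]
If $\|z\|\le1$, then $|s_z|\le CNe^{a/2}\le e^a$.

The vectors $z$ for which $s_z$ vanishes to order $t$ form a subspace of codimension at most $M_\ell(t)$. Suppose that $N|A|>2M_\ell(t)$. The orthogonal projection to this subspace has a diagonal entry greater than $1/2$. Thus the subspace contains $z$ with $\|z\|\le1$ and $z_{k\alpha}>1/2$ for some $k,\alpha$.

Evaluate $s_z$ at $(x_k,y)$, where $\dist(y,\alpha o_{i'})\le2a$. The terms with $\gamma=1$ have sum of norm at most $C_0-1$, and of norm $z_{k\alpha}$ when $y=\alpha o_{i'}$. The terms with $\gamma\in P\smallsetminus\{1\}$ vanish, by the choice of the $f_l$ and of $g_{x_k}$. In a term indexed by $\gamma\notin P$ and $\alpha'\in A$, the elements $\gamma$ and $\alpha'^{-1}\gamma\alpha$ do not both lie in $F$. By~\eqref{E:peak}, these terms total at most $1/4$ when $F$ is large enough in terms of $a$. So $(x_k,s_z)$ is a witness for $(\alpha,i,i')$, a contradiction.
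\end{proof}

\begin{cor}\label{C:size}
We have $|D(t,a)|\le CM_a(t)/a^2$.
\end{cor}

\begin{proof}
Take $P=\Gamma$. Use the $n^2$ points of $U_i$ whose coordinates are $\delta/2$ times $n$th roots of unity. Lagrange interpolation gives sections $f_k$ of $L^{2n-2}$ on $X$ bounded by $C^n$. Apply Lemma~\ref{L:count} with $n=\lfloor ca\rfloor$.
\end{proof}

A witness is controlled over just one point $x'$. Taylor expansion spreads this control over $U_i$, at the cost of curvature in the first variable only. Write $\omega_1,\omega_2,\dots$ for the pullbacks of $\omega$ from the factors of a product.

\begin{lemma}\label{L:psh}
For $t\ge Ca$, there is $u\colon Z\to[-\infty,0]$ such that:
\begin{enumerate}
\item $e^u$ is continuous, its zero set is analytic, and $dd^cu\ge-C(a\omega_1+\omega_2)$;
\item $u-\frac t2\log\dist(\cdot,\Delta)$ is bounded above near $\Delta$;
\item $u\ge-C$ on $U_i\times\gamma U_{i'}$, for all $i,i'$ and all $\gamma\notin D(t,a)$.
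\end{enumerate}
\end{lemma}

\begin{proof}
Over the $i$th chart, trivialize the factor $L^\ell$. Set $k:=C_1a$, with $C_1$ an integer chosen below. Over the ball of radius $2$, let
\[
 J_i(x,y)\ :=\ \sup\,|\partial_x^\nu s(x,y)|/\nu!\,.
\]
The supremum is over $|\nu|\le k$, $\ell\le a$, and sections $s$ with $|s|\le e^a$ that vanish to order $t$. Cauchy's estimates give $J_i\le e^{Ca}$. Applied to Taylor polynomials, they give $J_i\le e^{Ca}J_{i'}$ on overlaps.

Given a witness $(x',s)$ for $(\gamma,i,i')$, rescale the frame to have norm one at $x'$, and set
\[
 T(x,y)\ :=\ \sum_{|\nu|\le k}\partial_x^\nu s(x,y)\,(x'-x)^\nu/\nu!\,.
\]
Then $|T|\le e^{Ca}J_i$. When $|x|\le2\delta$, we have $|T-s(x',y)|\le e^{C'a}2^{-k}$ with $C'$ independent of $C_1$. Choose $C_1$ so that this is at most $1/16$. Let $\psi\ge0$ be a smoothing of $\dist(\cdot,\gamma o_{i'})$. By~\eqref{E:witness}, the function $\log|T|-\psi(y)$ is at most $C$ when $|x|\le2\delta$, and at least $-C$ on $U_i\times\gamma U_{i'}$.

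Let $0\le\chi_i(x)\le1$ vanish on $U_i$ and equal $1$ for $|x|\ge2\delta$. Take the supremum, over all charts and witnesses, of the functions
\[
 \log J_i-C_2a-C_3a\chi_i\qquad\text{and}\qquad\log|T|-\psi-C_3a\chi_i .
\]
Choose $C_2$ to make the first kind negative. Choose $C_3$ so that, where $\chi_i=1$, both kinds are at most $\log J_{i''}-C_2a$ for any chart with $x\in U_{i''}$. Then the edges of the charts do not affect the supremum, which is at most $C$. Subtract this constant to obtain $u$.

The exponentials of these functions are equicontinuous, and each function has the curvature bound in (1). The zero set of $e^u$ is that of the $J_i$. This gives (1) and (3). The derivatives $\partial^\nu_xs$ are uniformly bounded and vanish to order $t-k\ge t/2$, which gives (2).
\end{proof}

\section{Counting triangles}\label{S:tri}

We first bound a space of leading terms by the products it generates in two sets of tangent variables. This is where we use that $X$ is a surface of general type.

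\begin{lemma}\label{L:hodge}
Let $j\ge a+3$, let $0\ne W\subset H^0(\PP,j\xi+(a+1)L)$, and set $W^+:=W\cdot H^0(\PP,H)$. Let $R_m$ be the span on $\PP\times_X\PP$ of the products of $m$ elements of $W^+$ from each factor. There is $q\ge0$ such that
\[
 \liminf_{m\to\infty}\frac{\dim R_m}{m^4}\ \ge\ \frac{q^2}4\qquad\text{and}\qquad\dim W\ \le\ C(aq+a^2j).
\]
\end{lemma}

\begin{proof}
By flattening, there are projective birational models $X'\to X$ and $\PP'\to\PP$, with $X'$ smooth and $p\colon\PP'\to X'$ flat, such that the base ideal of $W$ is invertible on $\PP'$. Let $\eta$ be the free part of $W^+$. We suppress pullbacks, and $K$ and $c_2$ denote the Chern classes of $\Omega$, so $\xi^2=K\xi-c_2$. Let $d>0$ be the fibre degree of $\eta$, and set
\[
 \beta:=p_*\eta^2,\quad\alpha:=p_*(\xi\eta),\quad v:=\eta^3,\quad e:=\xi\eta^2,\quad b:=L\beta>0.
\]
The class $\beta$ is nef. Put $q^2:=\beta^2$.

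The system $W^+$ maps $\PP'$ birationally to a nondegenerate threefold of degree $v$, so $\dim W\le v+3$. Likewise $R_1$ maps the irreducible fourfold $\PP'\times_{X'}\PP'$ birationally to a variety of degree $(\eta_1+\eta_2)^4\ge6\eta_1^2\eta_2^2=6q^2$. This gives the first inequality. For the second, we claim that
\begin{align}
 \tfrac12K\beta-e\ &\le\ Cq,\label{E:hodge}\\
 v+3\lambda(se-2b)\ &\le\ C_s\lambda^2j,\label{E:morse}
\end{align}
where $\lambda:=a+3$ and $s$ is any integer larger than a constant depending on $X$ and $L$.

Given these, note that $K\beta\ge cb$, as $K$ is big. As $v\ge0$,~\eqref{E:morse} gives $e\le2b/s+C_s\lambda j$. Fixing $s$ large,~\eqref{E:hodge} gives $b\le C(q+aj)$. Since $H$ is ample, $e\ge-2b$. Then~\eqref{E:morse} gives $v\le C(ab+a^2j)$, as required.

We prove~\eqref{E:hodge}. The form $(D,D')\mapsto DD'\eta$ has at most one positive direction, and is positive on $L$. The classes $d\eta-\beta$ and $d\xi-\alpha$ are orthogonal to every class from $X'$, so it is negative semidefinite on their span. Writing $\alpha_0:=\alpha-\frac d2K$ and $\tau:=\frac12K\beta-e$, the Cauchy--Schwarz inequality reads
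\begin{equation}\label{E:CS}
 (\alpha_0\beta+d\tau)^2\ \le\ (q^2-dv)\bigl(\alpha_0^2+d^2(c_2-K^2/4)\bigr),
\end{equation}
and both factors on the right are nonnegative.

For the form $(D,D')\mapsto DD'\beta$, the class $L$ is isotropic, is not in the kernel, and is orthogonal to $\eta-d\xi$. Hence $(\eta-d\xi)^2\beta\le0$, which says that $2d\,\alpha_0\beta\ge q^2\ge0$. The Hodge index theorem on $X'$ gives $(\alpha_0\beta)^2\ge\alpha_0^2q^2$. So when $\tau\ge0$,~\eqref{E:CS} implies that $\tau^2\le(c_2-K^2/4)q^2$.

We prove~\eqref{E:morse}. Every torsion-free rank one quotient of $\Omega$ has pseudoeffective first Chern class~\cite{Miy}. This class is not numerically trivial, as $\Omega$ has no big line subsheaf~\cite{Bog}. Thus all Harder--Narasimhan slopes of $\Omega$ with respect to $L$ are positive. By the Mehta--Ramanathan theorem, $\Omega$ is ample on a general curve $B$ in a fixed multiple of $|L|$. For large $s$, the class $s\xi-2L$ is then ample over a general $B$.

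Set $\zeta:=\eta+\lambda(s\xi-2L)$. It is not big, since $(j+1+s\lambda)\xi-\lambda L-\zeta$ is effective. It is $p$-nef, and nef over $B$. Add a small ample rational class to obtain $\zeta'$, and let $\mathcal E:=p_*\mathcal O(m\zeta')$ for $m$ large and divisible. The higher direct images vanish, and $\mathcal E|_B$ remains globally generated after any fixed negative twist. So no nonzero map $\mathcal E|_B\to K_{X'}(-kB)|_B$ exists for any $k\ge0$, and therefore $\operatorname{Hom}(\mathcal E,K_{X'})=0$.

By Serre duality $H^2(\PP',m\zeta')=0$, and Riemann--Roch gives $\operatorname{vol}(\zeta')\ge\zeta'^3$. In the limit, $\zeta^3\le0$. Expanding $\zeta^3$ gives~\eqref{E:morse}, since $|(s\xi-2L)^2\eta|\le C_sH^2\eta\le C_sj$.
\end{proof}

Define the set of \emph{triangles}
\[
 \calT(t,a)\ :=\ \{(g,h)\in D(t,a)\times D(t,a)\mid g^{-1}h\in D(t,a_0)\}.
\]

\begin{prop}\label{P:tri}
Let $j\ge Ca$ and $r:=j\max(\dim W^a_j,\,a^2j)/a^2$. Then $|\calT(30j,a)|\ge cr^2$.
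\end{prop}

\begin{proof}
Set $t:=30j$ and $\calT:=\calT(t,a)$. Let $u$ and $u'$ be given by Lemma~\ref{L:psh} for $a$ and $a_0$. On $Z_3:=\tX^3/\Gamma$, with small diagonal $\Delta_3$, consider
\[
 w_0(x,y,z)\ :=\ \max\{u(x,y),\ u(x,z),\ u'(y,z)\}.
\]
Then $dd^cw_0\ge-C\varpi$, where $\varpi:=a\omega_1+\omega_2+\omega_3$. Also, $w_0\ge-C_1$ outside a union $Q$ of at most $C|\calT|$ closed unit balls.

Let $\chi$ be a cutoff equal to $1$ near $Q$. Take $w_0+(C_1+2)\chi-1$, and replace it outside $Q$ by its positive part. Subtract $C_1+1$ times a cutoff equal to $1$ on the support of $\chi$. The result $w$ satisfies $w\le0$ and $dd^cw\ge-C\varpi$, and differs from $w_0$ by a bounded function. It vanishes outside a neighbourhood of $Q$ of bounded radius.

Restrict $w$ to the fibre $\tX\times\tX$ over a very general point $x$. The polar set of $u(x,\cdot)$ is compact and analytic. By Proposition~\ref{P:basic}(3), the pole of $w$ at $(x,x)$ is isolated. Its Lelong number is at least $t/2$, so it carries Monge--Amp\`ere mass at least $ct^4$~\cite[Chapter III]{Dem}. Truncate $w$ from below away from this pole, and apply Stokes' theorem to $(C(\omega_2+\omega_3)+dd^cw)^4$. We obtain
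\begin{equation}\label{E:floor}
 j^4\ \le\ C|\calT|.
\end{equation}

Now let $\mathcal L:=(L^a\boxtimes L\boxtimes L)^k$, where the constant $k\ge8$ is so large that the curvature of $\mathcal L$ plus $dd^cw$ is at least $\varpi$. Among the $L^2$ holomorphic sections of $\mathcal L^m$, let $E_m$ be the orthogonal complement of those vanishing to order $6mj$ along $\Delta_3$. We estimate $\dim E_m$ for large $m$ in two ways.

Let $\chi'$ be a cutoff equal to $1$ near the support of $w$. Its support $Q'$ has volume at most $C|\calT|$. For $s\in E_m$, the $L^2$ estimate on complete K\"ahler manifolds~\cite[Chapter VIII]{Dem} solves $\bar\partial f=s\,\bar\partial\chi'$ with $\int|f|^2e^{-mw}\le\int_{Q'}|s|^2$. Then $(1-\chi')s+f$ is holomorphic and vanishes to order at least $mt/4-4\ge6mj$. Thus it is orthogonal to $s$, and
\[
 \|s\|\ \le\ \|\chi's-f\|\ \le\ 2\|s\|_{L^2(Q')}.
\]
Square this and sum over an orthonormal basis of $E_m$. The mean value inequality, on polydiscs of radius $(am)^{-1/2}$ in $x$ and $m^{-1/2}$ in $y,z$, bounds the Bergman density of $\mathcal L^m$ by $Ca^2m^6$. Hence
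\[
 \dim E_m\ \le\ Ca^2m^6|\calT|.
\]

For the lower bound we may assume that $W:=W_j^a\ne0$. Let $m\le n<2m$ and $0\le n'\le j$. Multiply $n$ sections with leading terms in $W$ by $n+n'$ sections from $X\times X$ with leading terms in $H^0(\PP,H)$. The orders $n(j+1)+n'$ take $m(j+1)$ distinct values. Form such a product in $(x,y)$ and another in $(x,z)$, multiply them, and adjust the degrees using a fixed section of $L$. We obtain $L^2$ sections of $\mathcal L^m$ of order less than $6mj$.

Their leading terms lie in $m^2(j+1)^2$ different bidegrees of $S^\bullet(\Omega\oplus\Omega)$. In each bidegree they span a space of dimension at least $\dim R_m$. Letting $m\to\infty$ gives $j^2q^2\le Ca^2|\calT|$. By Lemma~\ref{L:hodge} and~\eqref{E:floor},
\[
 r^2\ \le\ C\,(j^2q^2/a^2+j^4)\ \le\ C|\calT|.\qedhere
\]
\end{proof}

\section{Approximate subgroups of the fundamental group}\label{S:main}

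We use two results from additive combinatorics. In the first, it matters that the size of $A$ does not depend on $K_2$.

\begin{prop}[{\cite[Theorem 2.44]{TV}, \cite[Theorem 4.6]{Tao}}]\label{P:BSG}
Let $D$ and $E$ be finite subsets of a group. Suppose that $g^{-1}h\in E$ for at least $|D|^2/K_1$ pairs $(g,h)\in D\times D$, and that $|E|\le K_2|D|$. Then some $A\subset D$ with $|A|\ge|D|/(8K_1)$ is covered by $K$ right translates of a $K$-approximate subgroup $S$ with $|S|\le K|D|$. Here $K$ depends only on $K_1$ and $K_2$.
\end{prop}

\begin{prop}[{\cite[Theorem 1.6]{BGT}}]\label{P:BGT}
A $K$-approximate subgroup is covered by $O_K(1)$ left cosets of a finitely generated virtually nilpotent subgroup of Hirsch length $O_K(1)$.
\end{prop}

We also need interpolation on infinite coverings, which is proved in Section~\ref{S:proof}.

\begin{lemma}\label{L:interp}
Let $\Lambda\ge1$, and let $a$ be sufficiently large in terms of $\Lambda$. Let $Y\to X$ be any infinite connected covering and $U\subset Y$ a lift of some $U_i$. There are $N=\lceil\Lambda a\rceil$ points $x_k\in U$ and sections $f_k$ of $L$ on $Y$ with $|f_k(x_l)|=\delta_{kl}$ and $|f_k|\le e^{a/2}$.
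\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:approx}]
Let $\Lambda$ be a large constant, specified at the end, and fix $a\ge2\Lambda$ as in Lemma~\ref{L:interp}. Let $G(n)$ be the maximum of $\max(\dim W_j^a,a^2j)$ over $j\le n$. It tends to infinity at most quadratically, so $G(30n)\le30^3G(n)$ for infinitely many $n$. For each such $n$ take $j\le n$ attaining $G(n)$. Set $t:=30j$, and let $r$ be as in Proposition~\ref{P:tri}. Along this sequence $j$ and $r$ tend to infinity, and $M_a(t)\le30^4a^2r$.

Lemma~\ref{L:W}, Corollary~\ref{C:size}, and Proposition~\ref{P:tri} give
\begin{gather*}
 M_2(t)\le Car,\qquad |\calT(t,a)|\ge cr^2,\\
 |D(t,a)|\le Cr,\qquad|D(t,a_0)|\le Ca^2r.
\end{gather*}
By Proposition~\ref{P:BSG}, some $A_n\subset D(t,a)$ with $|A_n|\ge c_1r$ is covered by $K$ right translates of a $K$-approximate subgroup $S_n$ with $|S_n|\le CKr$. The constant $K$ depends on $a$, but $c_1$ does not.

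Pass to a subsequence so that $|S_n^2\cap\gamma S_n^2\gamma^{-1}|/|S_n|$ converges for every $\gamma\in\Gamma$. By Ruzsa's covering lemma, the limit is positive exactly when $\gamma$ commensurates $(S_n)$. These elements form a subgroup $P$.

Suppose that $P$ has infinite index. For any $g,h\in\Gamma$ we have
\[
 |\gamma S_ng\cap S_nh|\ \le\ |\gamma S_n^2\gamma^{-1}\cap S_n^2|.
\]
Let $F$ be the finite set of Lemma~\ref{L:count}. It follows that only $o(r)$ elements $\alpha\in A_n$ have $\gamma\alpha\in A_nF$ for some $\gamma\in F\smallsetminus P$. Remove them. Apply Lemma~\ref{L:count} with $\ell=2$ to the remaining set, using the sections on $P\backslash\tX$ from Lemma~\ref{L:interp}. This gives
\[
 (c_1-o(1))\,r\ \le\ \frac{CM_2(t)}{\Lambda a}\ \le\ \frac{Cr}{\Lambda}.
\]
As $c_1$ and $C$ are independent of $a$ and $\Lambda$, this is false for large $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
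Suppose that $X$ has no nonzero symmetric differential. In a group with finite conjugacy classes, the torsion elements form a locally finite subgroup with torsion-free abelian quotient~\cite{Neu}. The torsion subgroup of the FC-centre $\Phi$ of $\Gamma$ is therefore finite. Dividing by it, we may assume that $\Phi$ is torsion-free abelian of finite rank. Its centralizer has finite index. Replacing $X$ by a finite covering, we may assume that $\Phi$ is central.

By Proposition~\ref{P:basic}(1), $\overline\Gamma:=\Gamma/\Phi$ is infinite. Theorem~\ref{T:approx} gives a sequence $S_n\subset\overline\Gamma$ commensurated by a finite index subgroup $P=\langle\gamma_1,\dots,\gamma_k\rangle$.

By Proposition~\ref{P:BGT}, along a subsequence $S_n$ is covered by boundedly many left cosets of a finitely generated virtually nilpotent group $G_n$ of a fixed Hirsch length $h$. Choose the subsequence and the groups so that $h$ is minimal. The groups
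\[
 G_n'\ :=\ G_n\cap\bigcap_{i=1}^k\gamma_i^{-1}G_n\gamma_i
\]
have the same covering property, so they have finite index in $G_n$ for large $n$.

Suppose that $h>0$. Then $P$ commensurates an infinite finitely generated torsion-free nilpotent group $G$, and acts linearly on its rational Malcev Lie algebra. The kernel $P_0$ of this action has finite index. Each of finitely many generators of $P_0$ centralizes a finite index subgroup of $G$, so $P_0$ centralizes some $\bar z\ne1$. Lift $\bar z$ to $z\in\Gamma$. Then $\gamma\mapsto[\gamma,z]$ is a homomorphism from the preimage of $P_0$ to $\Phi$. It is trivial by Proposition~\ref{P:basic}(1). Thus $z\in\Phi$, a contradiction.

Suppose that $h=0$. Then $G_n'$ is finite and $|G'_n|\to\infty$. Let $F_n'\subset F_n$ be the preimages of $G_n'\subset G_n$, and lift the $\gamma_i$ to $\Gamma$. The torsion subgroup $T_n$ of $F_n$ has bounded order, and $F_n/T_n$ is torsion-free abelian. For $f\in F_n'$, the elements $f$ and $\gamma_if\gamma_i^{-1}$ of $F_n$ have the same $|G_n|$th power, so they agree modulo $T_n$. Thus $\gamma_i$ has at most $|T_n|$ conjugates under $F'_n$. The common centralizer of the $\gamma_i$ lies in $\Phi$, so $|G_n'|\le|T_n|^k$. This is again a contradiction.
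\end{proof}

\section{Proof of Lemma~\ref{L:interp}}\label{S:proof}

A failure of interpolation gives a potential that is large on $U$ and has small total mass. We show that its rescaled translates converge to positive pluriharmonic functions, in the manner of a Patterson--Sullivan limit, and that these contradict Proposition~\ref{P:forms}. In this section constants may depend on $\Lambda$.

By property (T), the Laplacian $\triangle$ on every infinite connected covering $Y$ has a spectral gap, uniformly in $Y$. Let $G$ be its Green function. Set $s:=a/3$.

\begin{lemma}\label{L:potential}
Suppose that the conclusion of Lemma~\ref{L:interp} fails for $(Y,U,a)$, with $a$ large. There is a positive measure $\mu$ on $Y$ of mass at most $Cs$ whose Green potential $v$ is at least $s$ on $U$. Moreover, $|v-h|\le C\sqrt s$ for a function $h$ with $dd^ch\le C\omega$.
\end{lemma}

\begin{proof}
Consider the evaluation functionals on $L^2$ sections of $L$ at points of $\overline U$. Choose $n\le N$ and $x_1,\dots,x_n\in\overline U$ to maximize $e^{2sn}$ times their Gram determinant.

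If $n=N$, each functional is at distance at least $e^{-s}$ from the span of the others. After moving the points slightly into $U$, this gives interpolating sections bounded by $Ce^s\le e^{a/2}$. Thus $n<N$. By maximality, the Bergman density $B'$ of the sections vanishing at $x_1,\dots,x_n$ is at most $e^{-2s}$ on $U$.

By~\eqref{E:peak}, the full Bergman density satisfies $c\le B\le C$, and we have $\int(B-B')=n$. By the mean value inequality, $B'\ge c/2$ outside at most $Cs$ unit balls. Set $h:=-\log(B'/\sup B)\ge0$, and let $\chi$ be a cutoff equal to $1$ near those balls. Outside them, $h$ and its first two derivatives are bounded. Hence $-\triangle(\chi h)=\mu-\rho$, where $\mu\ge0$ and $\rho$ is $C$ times the indicator function of the support of $\chi$.

Both $\mu$ and $\rho$ have mass at most $Cs$. By the spectral gap and local elliptic estimates, the Green potential of $\rho$ lies between $0$ and $C\sqrt s$. Adding it to $\chi h$ gives $v$.
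\end{proof}

Let $O\subset\hX$ be an open ball containing a fundamental domain. Let $\mathcal S$ be the cone of positive superharmonic functions on $\hX$, with the $L^1_{\rm loc}$ topology, and set $I(\phi):=\int_O\phi$. The weak Harnack inequality gives $\inf_O\phi\ge cI(\phi)$, and $I\colon\mathcal S\to(0,\infty)$ is continuous and proper. Regard $v$ as a function on $\hX$. Its translates $v\circ\gamma$ are indexed by $\pi_1(Y)\backslash\Pi$.

\begin{lemma}\label{L:levels}
The number of cosets $\gamma$ with $I(v\circ\gamma)\ge\sigma$ is at most $Cs/\sigma$ for all $\sigma>0$. It is at least $cs/\sigma$ when $\sigma\le cs$.
\end{lemma}

\begin{proof}
The Dirichlet energy of $\min(v,\sigma)$ is at most $\sigma\mu(Y)$. The spectral gap gives $\operatorname{vol}\{v\ge\sigma\}\le Cs/\sigma$, and the weak Harnack inequality gives the upper bound.

Let $y_0$ be the centre of $U$ and $g:=G(y_0,\cdot)$. By the maximum principle, $v\ge csg$ outside $U$. The flux of $g$ through its level sets is $1$, so $\int_{\tau<g<2\tau}|\nabla g|^2=\tau$. As $|\nabla g|\le Cg$ away from $y_0$, this region has volume at least $c/\tau$ for small $\tau$. Harnack's inequality for $g$ gives the lower bound.
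\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:interp}]
Suppose that it fails for a sequence $(Y,U,a)$ with $a\to\infty$. We have $\sum_\gamma\mu(\gamma O)\le Cs$. By the pigeonhole principle there is $\sigma\in[s^{2/3},s^{3/4}]$ such that the cosets with
\[
 \sigma/\log s\ \le\ I(v\circ\gamma)\ \le\ \sigma\log s
\]
contribute $o(s)$ to this sum. Consider the $\Pi$-invariant measures
\[
 \nu_s\ :=\ \frac\sigma s\sum_{\gamma\in\pi_1(Y)\backslash\Pi}\delta_{(v\circ\gamma)/\sigma}
\]
on $\mathcal S$. By Lemma~\ref{L:levels}, a subsequence converges vaguely to a nonzero invariant measure $\nu$ with
\begin{equation}\label{E:tail}
 \nu\{I>\tau\}\ \le\ C/\tau\qquad\text{for all }\tau>0.
\end{equation}

The Riesz mass of $\phi$ on $O$ is lower semicontinuous on $\mathcal S$. By our choice of $\sigma$, it vanishes $\nu$-almost everywhere. By invariance, almost every $\phi$ is harmonic on $\hX$. As $\sqrt s/\sigma\to0$, Lemma~\ref{L:potential} gives $dd^c\phi\le0$ on the support of $\nu$. Hence almost every $\phi$ is pluriharmonic.

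Suppose that almost every $\phi$ is constant. Choose a continuous, compactly supported function $\psi$ on $(0,\infty)$ with $\int\psi(I)^2\,d\nu>0$. After normalization, the functions $\gamma\mapsto\psi(I(v\circ\gamma)/\sigma)$ are almost invariant vectors in $\ell^2(\pi_1(Y)\backslash\Pi)$. As the coverings are infinite, this contradicts property (T).

Fix $o\in\hX$. For pluriharmonic $\phi$, let $f_\phi$ be the holomorphic function with real part $\phi$ that is real at $o$, and set
\[
 \theta_\phi\ :=\ e^{-f_\phi}\,df_\phi .
\]
On each compact subset of $\hX$, Harnack's inequality bounds $|\theta_\phi|$ by a function of the form $CI(\phi)e^{-cI(\phi)}$. This lies in $L^2(\nu)$ by~\eqref{E:tail}. Thus $\theta$ is a holomorphic one-form with values in $L^2(\nu)$, and it is nonzero by the previous paragraph. For $\gamma\in\Pi$,
\[
 \gamma^*\theta_\phi\ =\ e^{-\sqrt{-1}\operatorname{Im}f_\phi(\gamma o)}\,\theta_{\phi\circ\gamma}.
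\]
The multiplier is a cocycle of modulus one, so $\theta$ is equivariant for a unitary representation of $\Pi$ on $L^2(\nu)$. This contradicts Proposition~\ref{P:forms}.
\end{proof}

\end{document}
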